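# OPERATOR NORM ESTIMATION OF LARGE COVARIANCE MATRICES UNDER ARBITRARY SPARSITY

Claude

*Autonomous unpublished manuscript*

This paper determines how accurately a well-conditioned covariance matrix of $p$ Gaussian variables can be estimated in the operator norm from $n$ observations, under any assumption that limits the sizes of its off-diagonal entries. The class of matrices need not be convex, ordered or permutation invariant. We show that the minimax risk agrees, up to powers of $\log(np)$, with a deterministic index built from the sizes and description lengths of masks. For convex classes the index reduces to a modulus of continuity. For every class, not knowing the order of the variables costs only logarithmic factors. The same index governs assumptions on the inverse covariance matrix when it is below $n^{-1/4}$ by a logarithmic factor, and the exponent $1/4$ is sharp. In particular, there is an assumption which gives the rate $n^{-1/6}$, up to logarithms, when placed on the covariance matrix, and permits no consistent estimate when placed on its inverse.

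**1. Introduction.** Principal components, discriminant functions and linear predictors all call for an estimate of a covariance matrix that is accurate in the operator norm. When $p$ is much larger than $n$, such an estimate exists only under structural assumptions. Bickel and Levina [5] proved that decay away from the diagonal is enough: banding the sample covariance matrix, or the Cholesky factor of the inverse, is then consistent if $(\log p)/n\to0$. They observed that each method of regularization rests on its own notion of sparsity, and they raised the cases of an unknown pattern and an unknown ordering.

Later work has treated these notions one at a time. Cai, Zhang and Zhou [10] found the optimal rate for the class of [5]. Thresholding was analyzed in [6, 16], and Cai and Zhou [11] proved its optimality for matrices with sparse rows. Levina and Vershynin [21] and Chen, Gittens and Tropp [12] bounded the error of a fixed mask, and multidimensional index sets are studied in [2, 26]. For the inverse, optimal rates are known under row sparsity [8], bandability [18] and bandability of the Cholesky factor [22]. The survey [9] describes the estimators and the least favorable families constructed for the various classes.

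General theories are available for other losses. Ozminkowski, Jiang and Neykov [23] describe the Frobenius risk over star-shaped classes of covariance matrices by local entropy. In sequence models, thresholding is nearly minimax when both the class and the norm depend monotonically on the absolute values of the coordinates [14]. The operator norm has no such monotonicity, since errors in different entries may cancel or reinforce one another. Thus a known pattern with $d$ entries per row gives a rate of about $(d/n)^{1/2}$, while an unknown one gives about $d/n^{1/2}$.

In this paper we find the minimax operator norm risk, up to logarithmic factors, for every class that is closed under decreasing the absolute values of the off-diagonal entries. To our knowledge no result of this generality was available. The upper bound extends the tradeoff between bias and variance that underlies banding, by letting the mask depend on the block being examined and charging for its description. The main point is that no procedure can do substantially better, whatever the class. We also ask whether an assumption is as useful on the inverse as on the covariance matrix, and identify the range of rates in which the answer is always yes.

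Section 2 defines the classes, the index and the estimator. Section 3 gives the main results, for the covariance matrix (Section 3.1), for convex classes and unions (Section 3.2) and for the inverse (Section 3.3). Section 4 contains examples and Section 5 a discussion. The proofs are in the Appendix.

**2. The model and the masking index.** We observe $\mathbf X_1,\dots,\mathbf X_n$, i.i.d. $\mathcal N_p(\mathbf 0,\Sigma)$, with $n,p\ge2$, and put

$$\hat\Sigma=\frac1n\sum_{i=1}^n\mathbf X_i\mathbf X_i^T,\qquad L=\log(np).$$

We write $\|M\|$ for the operator norm, $\|M\|_F$ for the Frobenius norm, $\langle M,M'\rangle=\operatorname{tr}(M^TM')$, and $|x|$ for the Euclidean norm. A number $0<\varepsilon_0\le1/2$ is fixed. Unless stated otherwise, the positive constants $c,C$ depend on $\varepsilon_0$ only.

2.1. *Solid classes.* Let $\mathcal K$ be a nonempty closed set of symmetric $p\times p$ matrices with zero diagonal. We call $\mathcal K$ *solid* if, together with $A$, it contains every symmetric $A'$ with $|a'_{ij}|\le|a_{ij}|$ for all $i,j$. Define

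$$\mathcal U(\mathcal K)=\{\Theta:\ \Theta-\operatorname{diag}(\Theta)\in\mathcal K,\ \ \varepsilon_0\le\lambda_{\min}(\Theta)\le\lambda_{\max}(\Theta)\le1/\varepsilon_0\}.$$

The assumption can be placed on $\Sigma$ or on $\Omega=\Sigma^{-1}$, which gives two minimax risks,

$$R_n(\mathcal K)=\inf_{\tilde\Sigma}\sup_{\Sigma\in\mathcal U(\mathcal K)}E\|\tilde\Sigma-\Sigma\|,\qquad R_n^{\rm inv}(\mathcal K)=\inf_{\tilde\Omega}\sup_{\Omega\in\mathcal U(\mathcal K)}E\|\tilde\Omega-\Omega\|.$$

Inversion is bi-Lipschitz on well-conditioned matrices, so it matters which matrix carries the assumption but not which one is estimated.

2.2. *Masks and their cost.* Let $S,T$ be disjoint nonempty subsets of $\{1,\dots,p\}$. We always write

$$s=|S|,\qquad t=|T|,\qquad k=s+t.$$

Let $\mathcal K_{S,T}$ be the set of nonnegative blocks $[|a_{ij}|]_{i\in S,j\in T}$ with $A\in\mathcal K$. For a block $B$ and $F\subset S\times T$, let $B(F)$ be the sum of the entries of $B$ over $F$.

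A *mask* is a nonempty subset of $S\times T$. A *code* assigns to each mask a length $\ell(F)\in[0,\infty]$ so that $\sum_Fe^{-\ell(F)}\le1$. The cost of a block is

$$\operatorname{cost}_\ell(B)=\min_{r\ge0,\ F_1,\dots,F_r}\Big\{B\Big((S\times T)\setminus\bigcup_jF_j\Big)+\sum_{j=1}^r\Big(\frac{|F_j|\,(k+\ell(F_j))}{n}\Big)^{1/2}\Big\}.\tag{1}$$

The first term is the bias from ignoring the entries outside the masks. The second is the noise inside them, where $k$ pays for the choice of a direction and $\ell(F_j)$ for the choice of a mask. The *masking index* of $\mathcal K$ is

$$\rho_n=\rho_n(\mathcal K)=n^{-1/2}+\max_{S,T}\rho(S,T),\qquad \rho(S,T)=\inf_\ell\sup_{B\in\mathcal K_{S,T}}\frac{\operatorname{cost}_\ell(B)}{\sqrt{st}}.\tag{2}$$

The use of code lengths follows the index of resolvability of Barron and Cover [3].

2.3. *The estimator.* For each $S,T$ fix a code under which all costs in $\mathcal K_{S,T}$ are at most $2\rho_n\sqrt{st}$. For $h\in\{k,2k,4k,\dots\}$ let $\mathcal G_h$ consist of the unions $F_1\cup\dots\cup F_r$, $r\ge0$, with $\sum_j(k+\ell(F_j))\le h$. A *contrast of level $h$* is a nonzero $p\times p$ matrix

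$$M=[u_iv_j\mathbf 1((i,j)\in G\setminus G')],\qquad G,G'\in\mathcal G_h,\quad u_i,v_j\in\{-1,1\}.$$

The matrices $e_ie_i^T$ are counted as contrasts of level 1.

Given a sample size $m$, obtain $M^\flat$ from $M$ by setting to zero the singular values that exceed $\|M\|_F(m/(hL))^{1/2}$. Define the seminorm

$$\|W\|_{(m)}=\sup_{(M,h)}\frac{|\langle M^\flat,W\rangle|}{\|M\|_F\sqrt h},$$

where the supremum is over all contrasts and their levels. The estimator is a measurable choice of

$$\hat\Sigma_{\mathcal K}\in\arg\min\{\|\hat\Sigma-\Theta\|_{(n)}:\Theta\in\mathcal U(\mathcal K)\}.\tag{3}$$

This is a minimum distance estimate of the kind called polyhedral by Juditsky and Nemirovski [20], here applied to a class that need not be convex.

**3. Main results.** All bounds hold for finite $n$ and $p$, with constants that do not depend on the class.

3.1. *Sparsity of the covariance matrix.*

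THEOREM 1. *For every solid class $\mathcal K$,*

$$c\,L^{-7/2}\min(1,\rho_n)\ \le\ R_n(\mathcal K)\ \le\ C\,L^{3/2}\min(1,\rho_n).$$

*The upper bound is attained by $\hat\Sigma_{\mathcal K}$.*

In particular, if $p$ grows polynomially in $n$, the index determines the exponent of the minimax rate.

For the lower bound we must construct a least favorable prior knowing only that every code is expensive. Duality gives a random nonnegative block whose sum over each fixed mask is unlikely to stand out from the noise. We prove that two independent copies of such a block have a small overlap (Lemma A.4). This is the quantity which controls detection in sequence models [1], and the passage from covers to well-spread measures is similar in spirit to the theory of expectation thresholds [17]. A sample covariance matrix with $p\gg n$ is far from a sequence model, and a further argument (Lemma A.5) bounds its likelihood ratio by rearranged overlaps. Finally we attach random signs to the rows. Combining signs across rows with mixtures within them is an idea of Cai and Zhou [11].

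3.2. *Convex classes and unions.* Convex classes need no code. Let

$$\omega_n=n^{-1/2}+\max_{S,T}\ \sup\{\|B\|:\ B\in\mathcal K_{S,T},\ \text{every row of }B\text{ has Euclidean norm}\le n^{-1/2}\}.$$

COROLLARY 1. *If $\mathcal K$ is solid and convex, then $\rho_n/4\le\omega_n\le(1+\log p)\rho_n$. Hence $R_n(\mathcal K)$ equals $\min(1,\omega_n)$ up to powers of $L$.*

Thus $\omega_n$ plays the role for the operator norm that the modulus of continuity of Donoho and Liu [15] plays for a linear functional. The next result bounds the price of not knowing which of several structures is present.

COROLLARY 2. *Let $\mathcal K$ be a finite union of solid classes $\mathcal K^\theta$. Suppose that, for all $S,T$, there are at most $e^{\kappa k}$ distinct sets among the $\mathcal K^\theta_{S,T}$. Then*

$$\rho_n(\mathcal K)\le(1+\kappa)^{1/2}\max_\theta\rho_n(\mathcal K^\theta).$$

*In particular, enlarging any solid class by all permutations of the variables increases $R_n$ by at most a factor $CL^{11/2}$.*

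3.3. *Sparsity of the inverse.* The difficulty of estimating a single row is measured by

$$r_n=n^{-1/2}+\sup_{A\in\mathcal K}\max_i\Big(\sum_j\min(a_{ij}^2,n^{-1})\Big)^{1/2}.$$

We show in the Appendix that $r_n\le(1+\log p)^{1/2}\rho_n$.

THEOREM 2. *For every solid class $\mathcal K$, $R_n^{\rm inv}(\mathcal K)\ge cL^{-7/2}\min(1,\rho_n)$. If*

$$\rho_nr_n\le c\,n^{-1/2}L^{-3/2}\tag{4}$$

*for a sufficiently small $c$, then also $R_n^{\rm inv}(\mathcal K)\le CL^2\rho_n$. Condition (4) holds whenever $\rho_n$ is at most a sufficiently small multiple of $n^{-1/4}/L$.*

So at rates faster than $n^{-1/4}$, every solid assumption is as useful on the inverse as on the covariance matrix. At every slower polynomial rate down to $n^{-1/6}$ we exhibit a failure, even among convex classes.

THEOREM 3. *Let $1/6\le\gamma\le1/4$. For every $n$ there are $p\le Cn^6$ and a convex solid class $\mathcal K$ such that*

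$$cn^{-\gamma}\le\rho_n\le Cn^{-\gamma},\qquad R_n^{\rm inv}(\mathcal K)\ge c\,n^{1/2-3\gamma}.$$

For $\gamma<1/4$ the ratio $R_n^{\rm inv}/R_n$ therefore grows as a power of $n$. For $\gamma=1/6$ we have $R_n\le Cn^{-1/6}(\log n)^{3/2}$, while $R_n^{\rm inv}$ stays bounded away from zero. Second-order effects of unestimable entries are known to limit the estimation of a single entry of $\Omega$ [24]. In Theorem 3 such effects accumulate over many entries and dominate the operator norm risk.

**4. Examples.** In this section constants may also depend on the fixed parameters of the class. The first two examples recover known rates up to logarithms.

EXAMPLE 1 (*Bandable matrices*). Suppose that $\sum_{j:|i-j|>b}|a_{ij}|\le C_0b^{-\alpha}$ for all $i$ and $b\ge1$, as in [5]. Give length zero to the intersection of $S\times T$ with the band of width $b$. This mask has at most $2b\min(s,t)$ elements, so

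$$\rho(S,T)\le C_0b^{-\alpha}+2(b/n)^{1/2}.$$

Hence $\rho_n\le Cn^{-\alpha/(2\alpha+1)}$, the rate of [10]. In the same way, matrices supported on a known graph of maximum degree $d\ge1$ have $\rho_n\le3(d/n)^{1/2}$.

EXAMPLE 2 (*Sparse rows*). Suppose that $\sum_j|a_{ij}|^q\le c_0$ for all $i$, where $0\le q<1$ and $d=c_0n^{q/2}\ge1$. Use the code $\ell(F)=|F|\log(2st)$ and mask the entries larger than $n^{-1/2}$. There are at most $d\min(s,t)$ of them, and the others sum to at most $dn^{-1/2}\min(s,t)$. Thus $\rho_n\le Cd(L/n)^{1/2}$, in agreement with [11].

EXAMPLE 3 (*Unknown locations*). Suppose that the variables sit at unknown points of $\mathbb R^m$, that $a_{ij}=0$ for points more than one unit apart, and that each point has at most $d$ others within unit distance. By Warren's bound on sign patterns of polynomials [28], $k$ points can induce at most $(Ck)^{mk}$ such graphs. Corollary 2 and Example 1 give

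$$\rho_n\le C(dmL/n)^{1/2}.$$

For fixed $m$, a sample of size $d$ times a power of $\log p$ suffices for consistency, as if the locations were known. Sparsity of the rows alone would require a sample of order $d^2$ when $p$ is large.

EXAMPLE 4 (*Variables on a tree*). Index the variables by the vertices of a complete binary tree with $p\ge Cn$. Suppose that, for all $i$ and $l\ge1$, the $|a_{ij}|$ with $j$ at distance at least $l$ from $i$ sum to at most $2^{-\alpha l}$. The largest balls of radius $l$ have about $2^l$ points, so this is the analogue of Example 1. Up to logarithms, the minimax rate is

$$n^{-2\alpha/(4\alpha+1)}\ \ \text{for }\alpha\le1/2,\qquad n^{-(2\alpha+1)/(4\alpha+4)}\ \ \text{for }\alpha\ge1/2,\tag{5}$$

which is strictly faster than on the line.

To see this we compute $\omega_n$. Let $B$ have row norms at most $\tau=n^{-1/2}$. Split it according to the distances $a$ and $b$ from the row and column vertices to their nearest common ancestor, and put $V=2^{a+b}$. Each part is a direct sum of blocks $B_0$ with at most $2^a$ rows and $2^b$ columns, and with row and column sums at most $V^{-\alpha}$. Thus $\|B_0\|\le\tau2^{a/2}$ and $\|B_0\|\le V^{-\alpha}$. For a nonnegative unit vector $x$ we also have $|B_0x|^2\le\tau\sum_i(B_0x)_i\le\tau V^{-\alpha}2^{b/2}$. Consequently

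$$\|B_0\|\le\min\{\tau V^{1/2},\ (\tau^2V^{1/2-\alpha})^{1/3},\ V^{-\alpha}\}.$$

The maximum over $V$ is (5), and summing over $a,b$ costs a factor $O(\log^2n)$. Conversely, take a constant $2^a\times2^b$ block between two sibling subtrees, with $a\ge b$ and entries $\min(\tau2^{-b/2},cV^{-\alpha}2^{-a})$. For the best $V$ its norm is of order (5), with $a=b$ if $\alpha\le1/2$ and with $b=0$ otherwise.

**5. Discussion.** I. The powers of $L$ have not been optimized. For particular classes, such as those of [10, 11], the known results have sharper logarithmic factors.

II. The estimator (3) requires knowledge of $\mathcal K$ and is not computationally efficient. An efficient version for all classes is unlikely, because Corollary 2 covers sparse spikes, for which there is evidence of a computational barrier [4].

III. Theorem 3 shows that $\rho_n$ does not determine $R_n^{\rm inv}$ at rates slower than $n^{-1/4}$. We do not know what replaces it there. We have also not treated general assumptions on the Cholesky factor.

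## APPENDIX: ADDITIONAL LEMMAS AND PROOFS

Write $H_j=1+1/2+\dots+1/j\le1+\log j$. Call a nonzero vector *flat* if its entries lie in $\{0,\pm1\}$. The first lemma is standard; see [7] for refinements.

LEMMA A.1. *If $M$ has at most $p$ rows and columns, then $\|M\|\le H_p\max|u^TMv|/(|u||v|)$, the maximum being over flat $u,v$. If $M$ has one column, $H_p$ may be replaced by $H_p^{1/2}$. If $D$ is $p\times p$, then*

$$\|D\|\le\max_i|d_{ii}|+4H_p\max\frac{|u^TDv|}{|u||v|},$$

*the maximum being over flat $u,v$ with disjoint supports.*

PROOF. Let $x$ be a unit vector with ordered absolute entries $x_1^*\ge x_2^*\ge\cdots$. It is a combination of normalized flat vectors with coefficients $(x_j^*-x_{j+1}^*)\sqrt j$. These sum to $\sum_jx_j^*(\sqrt j-\sqrt{j-1})\le H_p^{1/2}$, which proves the first two claims. For the third, the off-diagonal part of $D$ is four times the expectation of the restriction of $D$ to $S\times S^c$, for a uniformly random set $S$. □

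LEMMA A.2. *Let $\Theta,\Theta'\in\mathcal U(\mathcal K)$, $D=\Theta-\Theta'$ and $1\le m\le n$. Then*

$$\|D\|\le CL\rho_n\sqrt n\,\big(\|D\|_{(m)}+(L/m)^{1/2}\big).$$

PROOF. Put $\zeta=\sqrt n(\|D\|_{(m)}+\varepsilon_0^{-1}(L/m)^{1/2})\ge1$. For a contrast $M$ of level $h$, the singular values of $M-M^\flat$ sum to at most $\|M\|_F(hL/m)^{1/2}$. Since $\|D\|\le1/\varepsilon_0$,

$$|\langle M,D\rangle|\le\zeta\|M\|_F(h/n)^{1/2}.\tag{A1}$$

In particular $|d_{ii}|\le\zeta\rho_n$.

Let $u,v$ be flat with disjoint supports $S,T$. Take optimal lists in (1) for the blocks of absolute entries of $\Theta$ and $\Theta'$, and merge them into one list $F_1,\dots,F_r$. With $h_j=k+\ell(F_j)$,

$$\sum_{(i,i')\in(S\times T)\setminus\bigcup F_j}|d_{ii'}|+\sum_j(|F_j|h_j/n)^{1/2}\le4\rho_n\sqrt{st}.\tag{A2}$$

Order the list so that $|F_j|/h_j$ is nonincreasing. Put $x_j=h_1+\dots+h_j$, and let $\varphi=(|F_j|/h_j)^{1/2}$ on $(x_{j-1},x_j]$ and $\varphi=0$ beyond $x_r$. Then $\varphi$ is nonincreasing and $\int\varphi=\sum_j(|F_j|h_j)^{1/2}$.

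For $g\ge-1$ let $G_g$ be the union of the $F_j$ with $x_j\le k2^g$, so that $G_{-1}$ is empty. For $g\ge0$, both $G_g$ and $G_{g-1}$ belong to $\mathcal G_{k2^g}$, and

$$|G_g\setminus G_{g-1}|\le\sum_{j:\,k2^{g-1}<x_j\le k2^g}h_j\varphi(x_j)^2\le k2^g\varphi(k2^{g-1})^2.$$

By (A1), the entries in $G_g\setminus G_{g-1}$ contribute to $u^TDv$ at most

$$\zeta n^{-1/2}k2^g\varphi(k2^{g-1})\le4\zeta n^{-1/2}\int_{k2^{g-2}}^{k2^{g-1}}\varphi$$

in absolute value. Summing over $g$ and using (A2) gives $|u^TDv|\le16\zeta\rho_n\sqrt{st}$. Now apply Lemma A.1. □

LEMMA A.3. *Let $Z_1,\dots,Z_m$ be i.i.d. $\mathcal N_p(\mathbf 0,\Gamma)$ and $W=m^{-1}\sum_iZ_iZ_i^T-\Gamma$. For $y\ge1$,*

$$P\big[\|W\|_{(m)}>Cy\|\Gamma\|(L/m)^{1/2}\big]\le e^{-yL}.$$

PROOF. The Hanson–Wright inequality [25] shows that, for a fixed $M$ and with probability at least $1-2e^{-x}$,

$$|\langle M,W\rangle|\le C\|\Gamma\|\big(\|M\|_F(x/m)^{1/2}+\|M\|x/m\big).\tag{A3}$$

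By the definition of a code, $|\mathcal G_h|\le e^h\sum_{r\ge0}e^{-kr}\le2e^h$. For each $k\le h$ there are at most $(4p)^k$ choices of $S$, $T$ and signs. So there are at most $e^{C_1hL}$ contrasts of level $h$, for an absolute constant $C_1$.

Apply (A3) to each $M^\flat$ with $x=(C_1+3)yhL$. By the definition of $M^\flat$, the right side is at most $Cy\|\Gamma\|\|M\|_F(hL/m)^{1/2}$. The exceptional probabilities sum to at most $\sum_{h\ge1}2e^{-3yhL}\le e^{-yL}$. □

The key to the lower bounds is the following lemma. A prime on a random block denotes an independent copy.

LEMMA A.4. *Let $0<\rho<\rho(S,T)$. There is a random $B$, taking finitely many values in $\mathcal K_{S,T}$, such that*

$$B(S\times T)=\frac{\rho\sqrt{st}}{16\log^2k},\qquad E\exp(n\langle B,B'\rangle)\le2^k.$$

PROOF. Let $N=st\le k^2/4$, so that $H_N\le2\log k$. Define

$$\mathcal B=\{\beta\in\sqrt n\,\mathcal K_{S,T}:\ \beta(S\times T)=\rho\sqrt{nN}/H_N\},\qquad z_\beta(F)=\beta(F)^2/|F|.$$

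Giving length zero to the full mask shows that $\rho\le(k/n)^{1/2}$. Hence all entries of every $\beta\in\mathcal B$ are at most $k^{3/2}$.

*Step 1. For every code $\ell$ there is $\beta\in\mathcal B$ with $z_\beta(F)\le k+\ell(F)$ for all $F$.*

Choose $B_0\in\mathcal K_{S,T}$ with $\operatorname{cost}_\ell(B_0)>\rho\sqrt N$. This cost is the value of a weighted set cover problem on $N$ points. Each mask is available at its price in (1), and each single point is also available at the corresponding entry of $B_0$. By Chvátal's theorem [13], the value of such a problem is at most $H_N$ times that of its linear programming relaxation. The dual program therefore has a solution $0\le B_1\le B_0$ with

$$B_1(F)\le\big(|F|(k+\ell(F))/n\big)^{1/2}\ \text{ for all }F,\qquad B_1(S\times T)\ge\rho\sqrt N/H_N.$$

By solidity, we obtain $\beta$ by scaling down $\sqrt nB_1$.

*Step 2. There is a finitely supported probability $\pi$ on $\mathcal B$ with*

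$$E_\pi\exp(z_\beta(F)/4)\le e^{2k}\quad\text{for all }F.\tag{A4}$$

Let $w$ be any probability on masks. The sets $\{F:z_\beta(F)>y\}$, for $\beta\ge0$ and $y\ge0$, are traces of half-spaces on the $2^N-1$ points $\mathbf 1_F/|F|^{1/2}$ of $\mathbb R^N$. By Sauer's lemma there are at most $2^{N(N+1)}$ such sets.

For an integer $x\ge1$, draw $n_x=\lceil2N^2e^x\rceil$ masks independently from $w$. A given set of $w$-measure at least $e^{-x}$ is missed with probability at most $e^{-2N^2}$. By the union bound, some list $\mathcal F_x$ of $n_x$ masks meets every one of our sets that has measure at least $e^{-x}$.

Put $\ell(F)=\min\{x+\log n_x:F\in\mathcal F_x\}$. This is a code, since $\sum_{x\ge1}e^{-x}<1$, and $k+\ell(F)\le3k+2x$ on $\mathcal F_x$. For the $\beta$ given by Step 1, the set $\{z_\beta>3k+2x\}$ misses $\mathcal F_x$, and so has measure less than $e^{-x}$. It follows that

$$\sum_Fw(F)e^{z_\beta(F)/4}\le e^{3k/4}\sum_{x\ge0}e^{(x+1)/2-x}<e^{2k}.$$

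If no $\pi$ satisfied (A4), the convex hull of the vectors $(e^{z_\beta(F)/4})_F$ would be disjoint from $\{y:y_F\le e^{2k}\text{ for all }F\}$. A separating hyperplane would give a probability $w$ for which the last sum is at least $e^{2k}$ for every $\beta\in\mathcal B$, a contradiction.

*Step 3. Moments of the overlap.*

Let $\nu\ll\pi$ be a probability with mean $\bar\beta$. Jensen's inequality, the variational formula for relative entropy and (A4) give

$$\bar\beta(F)^2/|F|\le E_\nu z_\beta(F)\le4\big(2k+\mathrm{KL}(\nu\|\pi)\big).$$

Taking for $F$ the $i$ largest entries of $\bar\beta$ bounds the square of the $i$th largest by the right side divided by $i$. Hence

$$\|\bar\beta\|_F^2\le4H_N\big(2k+\mathrm{KL}(\nu\|\pi)\big).\tag{A5}$$

This is an analogue of the level-one inequality for Boolean functions [27].

For $\mathbf e=(e_1,\dots,e_j)\in(S\times T)^j$ put $a_{\mathbf e}=E_\pi\beta_{e_1}\cdots\beta_{e_j}$. Then

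$$m_j:=E\langle\beta,\beta'\rangle^j=\sum_{\mathbf e}a_{\mathbf e}^2.$$

Because $\beta$ is nonnegative, each $\mathbf e$ with $a_{\mathbf e}>0$ defines a probability $\nu_{\mathbf e}$ with density $\beta_{e_1}\cdots\beta_{e_j}/a_{\mathbf e}$ with respect to $\pi$. Summing over these $\mathbf e$,

$$m_{j+1}=\sum_{\mathbf e}a_{\mathbf e}^2\,\|E_{\nu_{\mathbf e}}\beta\|_F^2,\qquad \mathrm{KL}(\nu_{\mathbf e}\|\pi)\le\tfrac12\log(k^{3j}/a_{\mathbf e}^2).$$

There are at most $k^{2j}$ terms, so by concavity of the logarithm

$$\sum_{\mathbf e}a_{\mathbf e}^2\,\mathrm{KL}(\nu_{\mathbf e}\|\pi)\le\tfrac12m_j\log(k^{5j}/m_j)\le\tfrac52jm_j\log k+1.$$

Together with (A5) this yields

$$m_{j+1}\le\Lambda(k+j)\max(m_j,1),\qquad\Lambda=32\log^2k.$$

Since $m_0=1$, we get $m_j\le\Lambda^jk(k+1)\cdots(k+j-1)$, and therefore

$$E\exp\Big(\frac{\langle\beta,\beta'\rangle}{2\Lambda}\Big)\le\sum_{j\ge0}\binom{k+j-1}{j}2^{-j}=2^k.$$

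The block $\beta/(2\Lambda n)^{1/2}$ has total sum $\rho\sqrt N/(8H_N\log k)$. Scaling it down to the stated sum completes the proof. □

For a block $B$ with disjoint row and column sets, let $\tilde B=\begin{pmatrix}0&B\\B^T&0\end{pmatrix}$. Let $f_B$ be the centered Gaussian density with covariance matrix $I+\tilde B$ (the *direct model*) or with inverse covariance matrix $I+\tilde B$ (the *inverse model*). Gaussian integration shows that, for $\|B\|,\|B'\|\le1/4$, the integral $\int f_Bf_{B'}/f_0$ equals

$$\det(I-\tilde B\tilde B')^{-1/2}\qquad\text{or}\qquad\Big(\frac{\det(I+\tilde B)\det(I+\tilde B')}{\det(I+\tilde B+\tilde B')}\Big)^{1/2},\tag{A6}$$

respectively.

LEMMA A.5. *Let $B,B'$ be nonnegative blocks with row sums at most $a$ and column sums at most $b$, where $ab\le1/16$. In both models,*

$$\log\int\frac{f_Bf_{B'}}{f_0}\le2V(B,B'),\qquad V(B,B')=\max_\Pi\operatorname{tr}(\tilde B\tilde B'\Pi),$$

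*where $\Pi$ ranges over permutation matrices.*

PROOF. Both blocks have norm at most $(ab)^{1/2}\le1/4$. A product of two matrices from $\{\tilde B,\tilde B'\}$ has row and column sums at most $ab$. A product of $2j-2$ of them is thus $(ab)^{j-1}$ times a doubly substochastic matrix. Such a matrix is bounded entrywise by a convex combination of permutation matrices.

A product of $2j$ factors in which both matrices occur has a cyclic shift beginning with $\tilde B\tilde B'$. Its trace is therefore at most $(ab)^{j-1}V$. Products of odd length have trace zero. Hence the logarithms of the expressions in (A6) are

$$\sum_{j\ge1}\frac{\operatorname{tr}(\tilde B\tilde B')^j}{2j}\qquad\text{and}\qquad\sum_{j\ge1}\frac{\operatorname{tr}[(\tilde B+\tilde B')^{2j}-\tilde B^{2j}-\tilde B'^{2j}]}{4j},$$

and each is at most $\sum_{j\ge1}(4ab)^{j-1}V\le2V$. □

PROOF OF THEOREM 1. By (3), $\|\hat\Sigma_{\mathcal K}-\Sigma\|_{(n)}\le2\|\hat\Sigma-\Sigma\|_{(n)}$. Lemmas A.2 and A.3 give $E\|\hat\Sigma_{\mathcal K}-\Sigma\|\le CL^{3/2}\rho_n$. The loss is also at most $1/\varepsilon_0$, so the upper bound follows.

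We prove the lower bound in the direct and inverse models at once. Varying one diagonal entry of the identity gives the bound $cn^{-1/2}$. It remains to treat $0<\rho<\rho(S,T)$, where by symmetry $s\ge t$. Take $B$ from Lemma A.4 and let $\mu=B(S\times T)$.

We first make $B$ regular. Since $\sum_{j\le t}j^{-1/2}\le2\sqrt t$, there is a $t'\ge1$ such that $t'$ columns each have sum at least

$$b=\frac{\mu}{2\sqrt{tt'}}.$$

Scale these columns down to have sum $b$, and set the others to zero. In the resulting block there is an $s'\ge1$ such that $s'$ rows each have sum at least

$$a=\frac{t'b}{s'H_s}.$$

Scale these rows down to have sum $a$, and set the others to zero. These operations keep $B$ in $\mathcal K_{S,T}$ and can only decrease overlaps.

Now condition on the most likely pair $(S',T')$ of retained rows and columns, which has probability at least $2^{-k}$. We obtain a random $S'\times T'$ block, again called $B$, with row sums equal to $a$ and column sums at most $b$. Here $a,b$ are nonrandom, and $E\exp(n\langle B,B'\rangle)\le8^k$.

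For fixed $\Pi$, the Cauchy–Schwarz inequality gives

$$E[\operatorname{tr}(\tilde B\tilde B'\Pi)]^j=\langle E\tilde B^{\otimes j},E(\tilde B\Pi)^{\otimes j}\rangle\le\|E\tilde B^{\otimes j}\|_F^2=E(2\langle B,B'\rangle)^j.$$

Expanding the exponential and summing over at most $k!$ permutations, we find

$$E\exp(nV(B,B')/2)\le(8k)^k.\tag{A7}$$

Set

$$\lambda=\min\Big\{\frac1{4\sqrt{ab}},\ \Big(\frac{s'}{32k\log(8k)}\Big)^{1/2}\Big\}\le\frac12.$$

Let $\xi$ be uniform on $\{-1,1\}^{S'}$ and independent of $B$. Let $\Theta$ be the identity plus the symmetric extension of $\lambda\operatorname{diag}(\xi)B$, padded with zeros. Then $\Theta\in\mathcal U(\mathcal K)$, and we use it as $\Sigma$ or as $\Omega$.

Let $P_\xi$ be the law of the sample given $\xi$, and $P_0$ its law under $\Sigma=I$. Sign changes of the variables preserve $P_0$. So Lemma A.5, Jensen's inequality and (A7) give

$$\mathrm{KL}(P_\xi\|P_0)\le\log\big(1+\chi^2(P_\xi,P_0)\big)\le\log E\,e^{2n\lambda^2V}\le4\lambda^2k\log(8k)\le s'/8.$$

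The $\xi_i$ are independent, so their mutual informations $I_i$ with the sample satisfy $\sum_iI_i\le s'/8$. By Pinsker's inequality, any guess of $\xi_i$ is wrong with probability at least $1/2-(I_i/2)^{1/2}$. The expected number of wrong guesses is thus at least $s'/4$.

Given an estimator $\tilde\Theta$, guess $\xi_i$ by the sign of $\sum_{j\in T'}\tilde\Theta_{ij}$. Each wrong guess means an error of at least $\lambda a$ in this row sum. The absolute errors of the row sums add up to at most $\sqrt{s't'}\,\|\tilde\Theta-\Theta\|$. Therefore

$$E\|\tilde\Theta-\Theta\|\ge\frac{\lambda a}{4}\Big(\frac{s'}{t'}\Big)^{1/2}\ge c\min\Big\{H_s^{-1/2},\ \frac{\mu}{H_s(tk\log(8k))^{1/2}}\Big\}.$$

Since $k\le2s$ and $k\le p$, the right side is at least $cL^{-7/2}\min(1,\rho)$. □

PROOF OF COROLLARY 1. Suppose that $B\in\mathcal K_{S,T}$ has row norms at most $n^{-1/2}$. Then $B(F)\le(|F|k/n)^{1/2}$ for all $F$, and so for every code

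$$\operatorname{cost}_\ell(B)\ge B(S\times T).\tag{A8}$$

The same holds for each submatrix of $B$. Lemma A.1 now gives $\omega_n\le H_p\rho_n$. Applied to a single column, it gives $r_n\le H_p^{1/2}\rho_n$. Neither bound uses convexity.

For the other direction assume $s\ge t$, and let $v$ be the maximum of $B(S\times T)$ over $B\in\mathcal K_{S,T}$ with $\|B\|_F^2\le k/n$. Write such a $B$ as $DB_0$, where $D$ is diagonal with entries $\max(1,\sqrt n|B^Te_i|)$. Then $\|B_0\|\le\omega_n$ and $\|D\|_F^2\le s+k\le3s$. Hence $v\le\sqrt{3st}\,\omega_n$.

The set $\mathcal K_{S,T}$ is convex and contains the center of the Frobenius ball. The support function of their intersection is therefore the infimal convolution of their support functions, and the infimum is attained. That is, for some $S\times T$ matrix $Q$,

$$\sup_{B\in\mathcal K_{S,T}}\sum_{i,j}b_{ij}(1-q_{ij})+(k/n)^{1/2}\|Q\|_F=v.$$

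Let $F=\{(i,j):q_{ij}>1/2\}$, so that $|F|^{1/2}\le2\|Q\|_F$. By solidity, the sum of any $B\in\mathcal K_{S,T}$ outside $F$ is at most twice the supremum above. Use the single mask $F$ with length zero, or no mask if $F$ is empty. This gives $\rho(S,T)\le2v/\sqrt{st}\le2\sqrt3\,\omega_n$. The bound on $\|B_0\|$ holds equally with $\omega_n-n^{-1/2}$ in place of $\omega_n$, so $\rho_n\le4\omega_n$. □

PROOF OF COROLLARY 2. For each distinct set $\mathcal K^\theta_{S,T}$ choose a nearly optimal code $\ell_\theta$. Then $\ell=\kappa k+\min_\theta\ell_\theta$ is a code, and $k+\ell\le(1+\kappa)(k+\ell_\theta)$ for every $\theta$. This proves the inequality. For a permuted class, $\mathcal K^\theta_{S,T}$ depends only on the original labels of the $k$ variables, so we may take $\kappa=\log p$. The last claim follows from Theorem 1. □

PROOF OF THEOREM 2. The lower bound was proved with Theorem 1, and the last sentence follows from $r_n\le H_p^{1/2}\rho_n$. Assume (4). It implies that $r_n^2L$ and $L^3/n$ are smaller than any prescribed constant, if $c$ is small enough.

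We first estimate the columns of $\Omega$ separately, using the sample covariance matrix $\hat\Sigma_0$ of $\lfloor n/2\rfloor$ observations. Let $d=\lfloor2nr_n^2\rfloor$. By the definition of $r_n$ we can write $\Omega e_i=b_i+g_i$, where $b_i$ has at most $d$ nonzero entries, $|b_i|\le1/\varepsilon_0$ and $|g_i|\le r_n$.

By (A3) and a union bound, the following hold with probability at least $1-Ce^{-L}$:

- all entries of all the vectors $(\hat\Sigma_0-\Sigma)b_i$ are at most $C(L/n)^{1/2}$ in absolute value;
- $x^T\hat\Sigma_0x\ge\varepsilon_0|x|^2/2$ for all $x$ with at most $2d$ nonzero entries.

The second statement uses a $1/4$-net on each support, and the fact that $dL/n$ is small.

Let $\hat b_i$ minimize $x^T\hat\Sigma_0x/2-x_i$ over vectors with at most $d$ nonzero entries. For $\delta=\hat b_i-b_i$,

$$\frac{\varepsilon_0}{4}|\delta|^2\le\frac12\delta^T\hat\Sigma_0\delta\le\delta^T(\Sigma-\hat\Sigma_0)b_i+\delta^T\Sigma g_i\le C|\delta|\sqrt L\,r_n.$$

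Hence $|\hat b_i-\Omega e_i|\le C_2\sqrt Lr_n$ for all $i$. Let $\mathcal V$ be the set of $\Theta\in\mathcal U(\mathcal K)$ with $|\hat b_i-\Theta e_i|\le C_2\sqrt Lr_n$ for all $i$. On the event above, $\Omega\in\mathcal V$. If a minimizer fails to exist or $\mathcal V$ is empty, we output $I$.

Split the remaining observations into $J=\lceil\log_2n\rceil$ batches of size $m=\lfloor n/(2J)\rfloor\ge cn/L$, with sample covariance matrices $\hat\Sigma_1,\dots,\hat\Sigma_J$. Starting from any $\Omega_0\in\mathcal V$, define

$$Y_j=2\Omega_{j-1}-\Omega_{j-1}\hat\Sigma_j\Omega_{j-1},\qquad\Omega_j\in\arg\min_{\Theta\in\mathcal V}\|Y_j-\Theta\|_{(m)}.$$

The matrix $Y_j$ is the Newton step used for bias correction in [19]. With $\Delta_j=\Omega_j-\Omega$,

$$\Omega-Y_j=\Omega_{j-1}(\hat\Sigma_j-\Sigma)\Omega_{j-1}+\Delta_{j-1}\Sigma\Delta_{j-1}.$$

Conditionally on the earlier data, Lemma A.3 bounds the seminorm of the first term by $CL/\sqrt n$ with probability at least $1-e^{-L}$. For a contrast of level $h$, the matrix $M^\flat$ has at most $h$ nonzero rows. The seminorm of the second term is therefore at most its largest row norm. This is at most $C\sqrt Lr_n\|\Delta_{j-1}\|$, because $\Omega$ and $\Omega_{j-1}$ both lie in $\mathcal V$.

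Since $\|\Delta_j\|_{(m)}\le2\|Y_j-\Omega\|_{(m)}$, Lemma A.2 and (4) give

$$\|\Delta_j\|\le CL^2\rho_n+CL^{3/2}\sqrt n\,\rho_nr_n\|\Delta_{j-1}\|\le CL^2\rho_n+\tfrac12\|\Delta_{j-1}\|.$$

Thus $\|\Delta_J\|\le CL^2\rho_n$ outside an event of probability at most $CL/(np)$. The loss is bounded on that event, and the theorem follows. □

PROOF OF THEOREM 3. We use the incidence matrix of points and lines in a finite plane. All but a rank one part of it can be cancelled through weak links to many auxiliary variables. Neither these links nor the rank one remainder can be detected.

*A factorization.* Let $q$ be the power of two in $[n^{1-2\gamma},2n^{1-2\gamma})$, and put $\omega=(q/n)^{1/2}$. Then $q^2\ge n$ and $q^{3/2}\le3n$. Let $\chi$ be a nontrivial additive character of the field $\mathbb F_q$. It takes the values $\pm1$. Define matrices indexed by $\mathbb F_q^2$:

$$U_1[(x,y),(x',z)]=\mathbf 1(x=x')\chi(zy)/\sqrt q,\qquad U_3[(a,z),(a',b)]=\mathbf 1(a=a')\chi(zb)/\sqrt q,$$

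$$U_2^\pm[(x,z),(a,z')]=\mathbf 1(z=z')\begin{cases}\chi(zax)/\sqrt q,&z\ne0,\\ \pm\mathbf 1(x=a),&z=0.\end{cases}$$

They are orthogonal and have at most $q$ nonzero entries in each row and column. Let

$$Q[(x,y),(a,b)]=q^{-1}\mathbf 1(y=ax+b),$$

and let $\bar Q$ have all entries $q^{-2}$. The matrix $Q$ is doubly stochastic, so $\|Q\|=1$. Summing $\chi(z(y+ax+b))$ over $z\ne0$ gives

$$\tfrac12(U_1U_2^+U_3+U_1U_2^-U_3)=\sqrt q\,(Q-\bar Q).\tag{A9}$$

*The class.* The variables consist of two vectors $X,Y$ of length $q^2$ and of $K$ auxiliary groups, each made of four layers of length $q^2$. Here $K=2C_3n^2q^4$ for a large integer constant $C_3$. Thus $p=(2+4K)q^2\le Cn^6$.

For group $l$ let $\Theta_l$ be symmetric and block tridiagonal, with identity diagonal blocks and superdiagonal blocks $-U_1/8$, $-U_2^\pm/8$, $-U_3/8$. Each sign is used for half of the groups. Let $G$ be the graph formed by the off-diagonal supports of the $\Theta_l$, together with the support of $Q$ placed between $X$ and $Y$. Its degrees are at most $2q$.

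A *weak pair* joins a coordinate of $X$ to the same coordinate of a first layer, or a coordinate of $Y$ to the same coordinate of a fourth layer. Let $\mathcal K$ consist of the symmetric matrices that are unrestricted on $G$, at most $\omega/\sqrt K$ in absolute value on weak pairs, and zero elsewhere. This class is convex and solid.

The weak pairs form disjoint stars with $K$ leaves, so their entries form a matrix of norm at most $\omega$. Using $G\cap(S\times T)$ as the only mask gives $\rho_n\le4\omega$. Applying (A8) to a star of $G$ with $q$ leaves and entries $n^{-1/2}$ gives $\rho_n\ge\omega$.

*The alternatives.* Let $T_0$ be the $4\times4$ tridiagonal matrix with diagonal $1$ and off-diagonal $-1/8$. Put $g_0=(T_0^{-1})_{11}=(T_0^{-1})_{44}$ and $g_1=(T_0^{-1})_{14}>0$. Each $\Theta_l$ is conjugate to $T_0\otimes I$ by the orthogonal matrix $\operatorname{diag}(I,U_1,U_1U_2^\pm,U_1U_2^\pm U_3)$. Hence the $(1,1)$ and $(4,4)$ blocks of $\Theta_l^{-1}$ are $g_0I$, and its $(1,4)$ block is $g_1U_1U_2^\pm U_3$.

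The null hypothesis is $\Omega^0=\operatorname{diag}(I,I,\Theta_1,\dots,\Theta_K)$. For a small constant $c_1$ put

$$\tau=c_1\omega,\qquad\eta=g_1\tau^2\sqrt q=g_1c_1^2q^{3/2}/n.$$

Let $D_1,D_2$ be diagonal matrices of random signs, and let $w_1,\dots,w_K$ be further random signs, all independent. The alternative $\Omega$ has the same blocks $\Theta_l$, and

$$\Omega_{XX}=\Omega_{YY}=(1+g_0\tau^2)I,\qquad\Omega_{XY}=\eta D_1QD_2.$$

Its block between $X$ and the first layer of group $l$ is $\tau w_lD_1/\sqrt K$. Its block between $Y$ and the fourth layer is $\tau w_lD_2/\sqrt K$. For small $c_1$, both $\Omega^0$ and $\Omega$ lie in $\mathcal U(\mathcal K)$, and $\|\Omega-\Omega^0\|\ge\eta$.

By (A9), the Schur complement of the auxiliary groups, which is the inverse covariance matrix of $(X,Y)$, equals

$$I+\tilde B,\qquad B=\eta D_1\bar QD_2=\eta uv^T.$$

Here $u,v$ are independent unit vectors with i.i.d. entries $\pm1/q$. In particular, the law of $(X,Y)$ does not depend on $w$.

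*The rank one part is undetectable.* For independent copies put $\alpha_1=u^Tu'$ and $\alpha_2=v^Tv'$. The squared singular values of $B+B'$ that can be nonzero are $\eta^2(1+\alpha_1)(1+\alpha_2)$ and $\eta^2(1-\alpha_1)(1-\alpha_2)$. So

$$\det(I+\tilde B+\tilde B')\ge(1-\eta^2)^2-2\eta^2(\alpha_1^2+\alpha_2^2).$$

For small $\eta$, (A6) gives $\int f_Bf_{B'}/f_0\le\exp(3\eta^2(\alpha_1^2+\alpha_2^2))$. The $\alpha_i$ are independent averages of $q^2\ge n$ random signs. Hence the $\chi^2$ divergence between the mixture law of the $n$ observations of $(X,Y)$ and their null law is at most

$$(1-6n\eta^2/q^2)^{-1}-1\le(1-6\eta^2)^{-1}-1.$$

This is small when $c_1$ is small.

*The weak pairs are undetectable.* Condition on $D_1,D_2$ and on all observations of $(X,Y)$, and let $Z$ be the sum of their squared lengths. The $w_l$ remain independent and uniform, so the groups are conditionally independent. The data of group $l$ have their null distribution shifted by $w_l$ times a fixed vector, whose squared Mahalanobis length is $a_l\le CZ/K$.

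A symmetric mixture of two such shifts has relative entropy at most $\log\cosh a_l\le a_l^2/2$ with respect to the null. The expected total is at most

$$CEZ^2/K\le Cn^2q^4/K,$$

which is small when $C_3$ is large.

Combining the two bounds by Pinsker's inequality and the triangle inequality, the mixture over $\Omega$ is within total variation distance $1/2$ of the null. Le Cam's two-hypothesis bound now gives $R_n^{\rm inv}(\mathcal K)\ge\eta/8\ge cn^{1/2-3\gamma}$. □
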